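# Character sheaves on spherical varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

We work over an algebraic closure $\mathbf k$ of a finite field $\mathbf F_q$ of characteristic $p$. We fix a connected reductive group $G$ defined over $\mathbf F_q$, with Frobenius map $F$, and an $F$-stable Borel subgroup $B$. Let $X$ be a variety with commuting left and right $G$-actions, on which $B\times B$ has finitely many orbits. The character sheaves on $X$ are obtained by averaging $B\times B$-monodromic perverse sheaves over conjugation by $G$. For $X=G$ they are those of Lusztig [L2]. For $X=G/K\times K\backslash G$, with $K$ a symmetric subgroup, they are the character sheaves on a symmetric space. These were introduced by Ginzburg [Gi] and studied over finite fields by Grojnowski [Gr] and Henderson [Hen].

A basic requirement on a theory of character sheaves (compare [L6]) is that the characteristic functions of the $F$-stable ones form a basis of the invariant functions. We prove this for every $X$ as above and for all $p$ and $q$ (Theorem 4.4). In particular, for any connected spherical subgroups $K_1,K_2$ defined over $\mathbf F_q$, character sheaves give a basis of the functions on $K_2^F\backslash G^F/K_1^F$ (Corollary 6.2).

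The basis property was known in the following cases:

- the group $G$ itself [L2], [L7];
- components of disconnected groups and the varieties $Z_{J,D}$, in terms of admissible complexes [L4, 26.5];
- some symmetric spaces of general linear groups [Gr], [Hen];
- the mirabolic and exotic spaces [FGT], [SS].

These results rest on explicit descriptions of the sheaves. To my knowledge the question was open for general symmetric spaces, and hence for general spherical ones. The proof below uses neither a classification nor cleanness. It does not produce a classification either.

The method may be compared with [L4, §§23, 24]. There a tensor product of induced complexes is lifted to pairs of flags and cut into finitely many orbits, and the trace formula turns the outcome into orthogonality relations. The unipotent contribution is isolated by varying a rank one local system on a torus [L4, 24.11]. Orthogonality fails in our setting (see 6.3). We apply an orbit argument to kernels in two variables, and show that their constituents are exterior products. Varying a local system on a torus then yields a kernel which inverts the Gram matrix.

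Two other ideas have precedents. Kernels lying in a tensor product of categories are used in [AGKRRV] to compute a categorical trace of Frobenius, and [GRV] computes that trace for character sheaves on $G$. The use of the skyscraper summand of the Springer sheaf goes back to [MV] and [Gi].

Sections 1 and 2 are preparatory. Section 3 contains the geometric argument and Section 4 deduces the basis theorem. Section 5 shows that the basis respects Lusztig series and is triangular with respect to families. Section 6 treats double cosets and a twisted version which covers Whittaker and Bessel models.

*Notation.* Varieties are reduced and separated, but may be reducible. We fix a prime $l\ne p$. The bounded derived category of constructible $\bar{\mathbf Q}_l$-sheaves on $Y$ is $\mathcal D(Y)$. Functors between such categories are assumed triangulated and $\bar{\mathbf Q}_l$-linear. A *constituent* of $M\in\mathcal D(Y)$ is a simple subquotient of some ${}^pH^i(M)$, and $\mathrm{Con}(M)$ is the set of constituents up to isomorphism. We fix an $F$-stable maximal torus $T\subset B$, with Weyl group $W$. Let $\mathfrak s$ be the group of rank one local systems on $T$ of finite order prime to $p$. We also regard these as local systems on $B$.

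## Contents

1. Constituents and weights.
2. Character sheaves on $X$.
3. Two kernels.
4. The basis theorem.
5. Series and families.
6. Double cosets.

## 1. Constituents and weights

**1.1.** For any functor $\Phi$, the long exact sequence of perverse cohomology gives

(a) $\mathrm{Con}(\Phi M)\subset\bigcup_{A\in\mathrm{Con}(M)}\mathrm{Con}(\Phi A)$.

We write $M'\prec M$ if $\mathrm{Con}(\Phi M')\subset\mathrm{Con}(\Phi M)$ for every functor $\Phi$. This relation is transitive. It holds when a shift of $M'$ is a direct summand of $M$.

We write $M\sim M'$ if $M\otimes V\cong M'\otimes V'$ for some nonzero finite dimensional graded vector spaces $V,V'$. This is an equivalence relation, preserved by functors, and it implies $\mathrm{Con}(M)=\mathrm{Con}(M')$.

Recall that $\boxtimes$ is $t$-exact. If $A,A'$ are simple perverse sheaves, then $A\boxtimes A'$ is simple and determines $A$ and $A'$.

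**1.2.** Let a connected linear algebraic group $R$ act on $Y$ by $a:R\times Y\to Y$. A right action is viewed as an action of the opposite group. Let $\mathcal L$ be a rank one local system of finite order on $R$. We say that $M\in\mathcal D(Y)$ has *weight* $\mathcal L$ if $a^*M\cong\mathcal L\boxtimes M$. (This is unrelated to Frobenius weights.) A complex of weight $\bar{\mathbf Q}_l$ is called *equivariant*.

By base change and the Künneth formula, weights are preserved by $f^*,f_!,f_*$ when $f$ is equivariant. Weights for two commuting actions combine to a weight for the product group. We show:

(a) *If $M$ has weight $\mathcal L$, so do its constituents and its cohomology sheaves. The latter are local systems on each orbit.*

The functors $a^*[\dim R]$ and $\mathcal L[\dim R]\boxtimes(-)$ are $t$-exact and take simple objects to simple objects. So for $A\in\mathrm{Con}(M)$ we have $a^*A\cong\mathcal L\boxtimes A'$ with $A'\in\mathrm{Con}(M)$. Restriction to $\{1\}\times Y$ gives $A'\cong A$. The cohomology sheaves have weight $\mathcal L$ by exactness of $a^*$ and $\mathcal L\boxtimes(-)$. On an orbit, such a sheaf is generically a local system and is isomorphic to all its translates. It is therefore a local system on the whole orbit.

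We set $\mathrm{Av}_R(M)=a_!(\bar{\mathbf Q}_l\boxtimes M)$. This complex is equivariant. The functor $\mathrm{Av}_R$ commutes with $f^*$ and $f_!$ for equivariant $f$. If $R'\subset R$ is a closed connected subgroup, a change of variable gives

(b) $\mathrm{Av}_R\mathrm{Av}_{R'}(M)\cong\mathrm{Av}_R(M)\otimes R\Gamma_c(R',\bar{\mathbf Q}_l)\sim\mathrm{Av}_R(M)$.

**Lemma 1.3.** *Suppose that $R$ and $R'$ act with finitely many orbits on $Y$ and $Y'$ respectively.*

(a) *A simple perverse sheaf on $Y$ of weight $\mathcal L$ is the intersection cohomology extension of a local system with finite monodromy on an orbit.*

(b) *A simple perverse sheaf on $Y\times Y'$ of weight $\mathcal L\boxtimes\mathcal L'$ has the form $S\boxtimes S'$, with $S,S'$ simple of weights $\mathcal L,\mathcal L'$.*

In (a) the support is irreducible and $R$-stable, so it is the closure of an orbit $O$. By 1.2(a), the sheaf extends an irreducible local system $\xi$ on $O$. The inverse image of $\xi$ under an orbit map $\pi:R\to O$ is a sum of copies of $\mathcal L$. Since $\pi$ is dominant, the image of $\pi_1(R)$ has finite index in $\pi_1(O)$. Hence $\xi$ has finite monodromy.

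In (b) we obtain in the same way an irreducible local system $\xi$ on some $O\times O'$. As $\pi\times\pi'$ is surjective, $\xi$ embeds in $R^0(\pi\times\pi')_*(\pi\times\pi')^*\xi$. By the Künneth formula, this sheaf is a sum of copies of $R^0\pi_*\mathcal L\boxtimes R^0\pi'_*\mathcal L'$. Both factors are local systems by 1.2(a). Thus $\xi=\xi_1\boxtimes\xi_2$ with $\xi_1,\xi_2$ irreducible, and our sheaf is the product $S\boxtimes S'$ of their extensions. Restricting the weight isomorphism to a point of $O'$ shows that $S$ has weight $\mathcal L$. The same applies to $S'$.

**Lemma 1.4.** *Let $\pi:\tilde Y\to G/B\times Y$ be a Zariski locally trivial principal $B$-bundle, and let $f:G/B\times Y\to Y$ be the projection. Let $P$ be a simple perverse sheaf on $\tilde Y$ which extends a local system with finite monodromy and has a weight $\mathcal L\in\mathfrak s$. Put $M=(f\pi)_!P$. Then $A\prec M$ for every $A\in\mathrm{Con}(M)$.*

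The complex $M$ has weight $\mathcal L$ for the trivial action of $B$. So $M=0$ unless $\mathcal L$ is trivial, which we now assume. Let $d=\dim B$. Then $P=\pi^*P'[d]$, where $P'$ is simple and again comes from a local system with finite monodromy [L2, I, 1.9]. By the decomposition theorem [BBD], $N=f_!P'$ is a direct sum of shifted simple perverse sheaves.

We have $M[-d]=f_!(P'\otimes\pi_!\bar{\mathbf Q}_l)$. The cohomology sheaves of $\pi_!\bar{\mathbf Q}_l$ are constant because $B$ is connected. The top one has degree $2d$ and rank one. Truncation therefore gives a distinguished triangle
$$M'\to M[-d]\to N[-2d]\to,$$
where $M'$ is an iterated extension of complexes $N[-i]$ with $i<2d$. In particular $\mathrm{Con}(M)\subset\mathrm{Con}(N)$, and so $A\prec N$.

It remains to check that $N\prec M$. Let $C\in\mathrm{Con}(\Phi N)$, and let $j$ be maximal such that $C$ occurs in ${}^pH^j(\Phi N)$. Then $C$ does not occur in ${}^pH^{j+2d+1}(\Phi M')$. By the long exact sequence, it occurs in ${}^pH^{j+2d}(\Phi M[-d])$. This completes the argument, and shows also that

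(a) $\mathrm{Con}(M)=\mathrm{Con}(f_!P')$.

## 2. Character sheaves on $X$

**2.1.** Let $X$ be a variety with commuting left and right actions of $G$. We call $X$ *spherical* if $B\times B$ has finitely many orbits on it. Normality is not required. The group $G$ is an example.

For $N\in\mathcal D(G)$ and $M\in\mathcal D(X)$, let $N*M$ be the direct image with compact support of $N\boxtimes M$ under $(g,x)\mapsto gx$. Define $M*N$ similarly from the right action. A *left* or *right weight* means a weight in $\mathfrak s$ for the left or right action of $B$. The complex $N*M$ inherits a left weight from $N$ and a right weight from $M$. The symmetric statement holds for $M*N$.

For $\mathcal L\in\mathfrak s$, let $\mathcal L_B\in\mathcal D(G)$ be $\mathcal L$ on $B$, extended by zero. Its left and right weights are both $\mathcal L$. We write $\mathrm{Av}$ and $\mathrm{Av}_B$ for averaging over the conjugation action $x\mapsto hxh^{-1}$ of $G$ and of $B$. We show:

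(a) *If $M$ has left weight $\mathcal L$, then $\mathcal L_B*M\sim M$ and $\mathrm{Av}(M*\mathcal L_B)\sim\mathrm{Av}(M)$. The same holds with left and right exchanged.*

The inverse image of $M$ under $(b,x)\mapsto b^{-1}x$ is $\mathcal L^{-1}\boxtimes M$. Hence $\mathcal L_B*M\cong M\otimes R\Gamma_c(B,\bar{\mathbf Q}_l)$. The inverse image of $M$ under $(b,x)\mapsto bxb^{-1}$ is $\mathcal L$ tensored with its inverse image under $(b,x)\mapsto xb^{-1}$. Hence $\mathrm{Av}_B(M)\cong M*\mathcal L_B$, and 1.2(b) applies.

**2.2.** Assume that $X$ is spherical. Let $\mathcal S(X)$ be the set of simple perverse sheaves on $X$ having both a left and a right weight. The set of *character sheaves* on $X$ is
$$\hat X=\bigcup_{S\in\mathcal S(X)}\mathrm{Con}(\mathrm{Av}\,S).$$
By 1.2(a), character sheaves are equivariant for conjugation. This is the usual horocycle definition; compare [MV], [Gr], [He]. In view of 1.4(a), $\hat G$ is the set defined in [L2].

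A subset $\mathcal I\subset\mathcal S(G)$ is an *ideal* if $\mathrm{Con}(S*S')\subset\mathcal I$ for all $S\in\mathcal I$ and $S'\in\mathcal S(G)$. For an ideal $\mathcal I$ we put
$$\mathcal I_X=\bigcup_{S\in\mathcal I,\ S'\in\mathcal S(X)}\mathrm{Con}(S*S')\subset\mathcal S(X),\qquad \hat X_{\mathcal I}=\bigcup_{S\in\mathcal I_X}\mathrm{Con}(\mathrm{Av}\,S).$$
By 2.1(a) we have $\mathcal I_G=\mathcal I$, and $\hat X_{\mathcal I}=\hat X$ when $\mathcal I=\mathcal S(G)$. Only this last case is needed in Section 4.

**Lemma 2.3.** (a) *If $S\in\mathcal S(X)$ and $A\in\mathrm{Con}(\mathrm{Av}\,S)$, then $A\prec\mathrm{Av}\,S$.*

(b) *If $S\in\mathcal S(G)$, $S'\in\mathcal S(X)$ and $S''\in\mathrm{Con}(S*S')$, then $S''\prec S*S'$.*

Apply Lemma 1.4 with $\tilde Y=G\times X$. For (a), take $\pi(h,x)=(hB,hxh^{-1})$ and $P=\bar{\mathbf Q}_l[\dim G]\boxtimes S$. The bundle action is $(h,x)\mapsto(hb^{-1},bxb^{-1})$. For (b), take $\pi(h,x)=(hB,hx)$ and $P=S\boxtimes S'$. The bundle action is $(h,x)\mapsto(hb^{-1},bx)$. In both cases $P$ has a weight for the bundle action, and the monodromy condition holds by Lemma 1.3(a).

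## 3. Two kernels

**3.1.** Let $Y,Y'$ be spherical. On $Y\times Y'$ we may convolve, or speak of weights, in either variable and on either side. Convolutions in different variables or on different sides commute, and each preserves the weights in the other three positions.

We write $N*_2E$ for left convolution in the second variable. Let $\mathrm{Av}^2$ denote averaging over conjugation by $G\times G$. Then $\mathrm{Av}^2(M\boxtimes M')\cong\mathrm{Av}\,M\boxtimes\mathrm{Av}\,M'$.

**Proposition 3.2.** *Let $\mathcal I$ be an ideal, $S\in\mathcal I$ and $E\in\mathcal D(Y\times Y')$. Suppose that $S*_2E$ has a left weight or a right weight in the first variable. Then every constituent of $\mathrm{Av}^2(S*_2E)$ has the form $A\boxtimes A'$ with $A\in\hat Y$ and $A'\in\hat Y'_{\mathcal I}$.*

Let $\mathcal L_1$ be the given weight in the first variable. Let $\mathcal L$ and $\mathcal L'$ be the left and right weights of $S$. Then $S*_2E$ has left weight $\mathcal L$ in the second variable.

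Let $\Theta$ be the functor which convolves with $(\mathcal L_1)_B$ on both sides in the first variable, and with $\mathcal L_B$ on the right in the second. The argument for 2.1(a), applied in each variable, gives
$$\mathrm{Av}^2(S*_2E)\sim\mathrm{Av}^2\Theta(S*_2E).$$
Since $S*\mathcal L'_B\sim S$, we also have
$$\Theta(S*_2E)\sim S*_2E',\qquad\text{where } E'=\Theta(\mathcal L'_B*_2E).$$

The complex $E'$ has a weight in all four positions. By 1.2(a) and Lemma 1.3(b), its constituents have the form $S_1\boxtimes S_2$ with $S_1\in\mathcal S(Y)$ and $S_2\in\mathcal S(Y')$. By 1.1(a), each constituent of $\mathrm{Av}^2(S*_2E')$ is then a constituent of some
$$\mathrm{Av}(S_1)\boxtimes\mathrm{Av}(S*S_2).$$
The constituents of the first factor lie in $\hat Y$. Those of the second lie in $\hat Y'_{\mathcal I}$, again by 1.1(a).

**3.3.** Let $X$ be spherical. Consider the maps
$$u:G\times X\to X\times X,\quad u(g,x)=(x,gx),\qquad v:X\times G\to X,\quad v(x,g)=gx.$$
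For $N\in\mathcal D(G)$ and $M\in\mathcal D(X)$ we define
$$\mathcal K(N)=\mathrm{Av}^2u_!(N\boxtimes\bar{\mathbf Q}_l)\in\mathcal D(X\times X),\qquad \mathcal N(M)=\mathrm{Av}^2v^*M\in\mathcal D(X\times G).$$
The maps $u$, $v$ and the projection $G\times X\to G$ commute with simultaneous conjugation by $G$. Applying 1.2(b) to the diagonal subgroup of $G\times G$, we obtain

(a) $\mathcal K(\mathrm{Av}\,N)\sim\mathcal K(N)$ and $\mathcal N(\mathrm{Av}\,M)\sim\mathcal N(M)$.

**Proposition 3.4.** *Let $\mathcal I$ be an ideal.*

(a) *If $C\in\hat G_{\mathcal I}$, every constituent of $\mathcal K(C)$ has the form $A\boxtimes A'$ with $A\in\hat X$ and $A'\in\hat X_{\mathcal I}$.*

(b) *If $A\in\hat X_{\mathcal I}$, every constituent of $\mathcal N(A)$ has the form $A'\boxtimes C$ with $A'\in\hat X$ and $C\in\hat G_{\mathcal I}$.*

For (a), choose $S\in\mathcal I$ with $C\in\mathrm{Con}(\mathrm{Av}\,S)$. Lemma 2.3(a) and 3.3(a) give $\mathrm{Con}\,\mathcal K(C)\subset\mathrm{Con}\,\mathcal K(S)$. Now $u_!(S\boxtimes\bar{\mathbf Q}_l)=S*_2\Delta$, where $\Delta$ is the constant sheaf on the diagonal. The map $u$ intertwines $(g,x)\mapsto(gb^{-1},bx)$ with the left action of $B$ in the first variable. Since $S$ has a right weight, $S*_2\Delta$ has a left weight in the first variable. Proposition 3.2 applies with $Y=Y'=X$.

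For (b), choose $S\in\mathcal I$, $S'\in\mathcal S(X)$ and $S''\in\mathrm{Con}(S*S')$ with $A\in\mathrm{Con}(\mathrm{Av}\,S'')$. Both parts of Lemma 2.3, together with 3.3(a), give
$$\mathrm{Con}\,\mathcal N(A)\subset\mathrm{Con}\,\mathcal N(S'')\subset\mathrm{Con}\,\mathcal N(S*S').$$
By base change, $v^*(S*S')\cong S*_2v^*S'$. This complex inherits from $S'$ a right weight in the first variable. Proposition 3.2 applies with $Y=X$ and $Y'=G$.

## 4. The basis theorem

**4.1.** From now on, varieties and actions are defined over $\mathbf F_q$. A *Weil complex* is a pair $(M,\phi)$ with $\phi:F^*M\xrightarrow{\sim}M$. Its characteristic function on $Y^F$ is $\chi_{M,\phi}$.

A simple perverse sheaf $A$ is *$F$-stable* if $F^*A\cong A$. For each such $A$ we fix an isomorphism $\phi_A$ and write $\chi_A=\chi_{A,\phi_A}$. Let $\mathbf K(Y)$ be the $\bar{\mathbf Q}_l$-vector space with a basis $[A]$ indexed by these $A$. Let $\chi$ be the linear map $[A]\mapsto\chi_A$. We attach to every Weil complex a class $[M,\phi]\in\mathbf K(Y)$, as follows.

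A simple object of the category of Weil perverse sheaves is of one of two kinds. It may be $(A,c\phi_A)$ with $c\in\bar{\mathbf Q}_l^*$; we then assign it the class $c[A]$. Otherwise it is a sum of $r\ge2$ isotypic components $M_j$ permuted cyclically by $\phi$; we then assign it $0$. We extend this by Jordan–Hölder series, and then by alternating sums of perverse cohomology. The resulting class is additive in distinguished triangles compatible with $\phi$, and $[M,c\phi]=c[M,\phi]$.

An object of the second kind is isomorphic to $(M,\zeta\phi)$, where $\zeta$ is a primitive $r$-th root of $1$; the isomorphism is $\bigoplus_j\zeta^j$. So any invariant which is homogeneous of degree one in $\phi$ vanishes on it. This has two consequences. First, $\chi[M,\phi]=\chi_{M,\phi}$ for every Weil complex. Second, $f^*$, $f_!$, $\otimes$ and $\boxtimes$ induce linear or bilinear maps on the spaces $\mathbf K$, compatibly with classes.

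These maps satisfy base change and the projection formula. By the trace formula, $\chi$ carries them to the corresponding operations on functions. In particular $*$, $\mathrm{Av}$, $\mathcal K$ and $\mathcal N$ are defined on the spaces $\mathbf K$. We show:

(a) *If $A$ is $F$-stable and equivariant for conjugation, then $\mathrm{Av}[A]=|G^F|\,[A]$.*

The inverse images of $[A]$ under $(h,x)\mapsto h^{-1}xh$ and under $(h,x)\mapsto x$ are multiples of the same basis element of $\mathbf K(G\times X)$. They agree on $\{1\}\times X$, so they are equal. Taking the direct image to $X$ gives (a).

**4.2.** Let $X$ be spherical, and let $\iota$ be inversion on $G$. For $\nu\in\mathbf K(G)$ and $\mu\in\mathbf K(X)$ we have

(a) $pr_{2!}(\mathcal K(\nu)\otimes pr_1^*\mu)=\mathrm{Av}(\nu*\mathrm{Av}\,\mu)$,

(b) $pr_{1!}(\mathcal N(\mu)\otimes pr_2^*\iota^*\nu)=\mathrm{Av}(\mathrm{Av}(\nu)*\mu)$.

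To see this, pull $\nu\boxtimes\mu$ back to $G^3\times X$ by $(g,h,h',x)\mapsto(g,x)$. By base change and the projection formula, both sides of (a) are its direct image under
$$(g,h,h',x)\mapsto h'\,\big(g\cdot(hxh^{-1})\big)\,h'^{-1}.$$
Likewise both sides of (b) are its direct image under $(g,h,h',x)\mapsto h'\big((hgh^{-1})\cdot x\big)h'^{-1}$.

For functions on $Y^F$ put $(f,f')=\sum_{y\in Y^F}f(y)f'(y)$. For $\alpha,\mu\in\mathbf K(Y)$ and $\beta\in\mathbf K(Y')$, the Künneth formula and the trace formula give

(c) $pr_{2!}((\alpha\boxtimes\beta)\otimes pr_1^*\mu)=(\chi\alpha,\chi\mu)\,\beta$.

Let $\hat X^F$ and $\hat X^F_{\mathcal I}$ be the sets of $F$-stable members of $\hat X$ and $\hat X_{\mathcal I}$. Let $\hat{\mathbf K}(X)$ and $\hat{\mathbf K}_{\mathcal I}(X)$ be their spans in $\mathbf K(X)$. If $A\boxtimes A'$ is $F$-stable, so are $A$ and $A'$. Hence Proposition 3.4 yields

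(d) $\mathcal K(\hat{\mathbf K}_{\mathcal I}(G))\subset\hat{\mathbf K}(X)\boxtimes\hat{\mathbf K}_{\mathcal I}(X)$ and $\mathcal N(\hat{\mathbf K}_{\mathcal I}(X))\subset\hat{\mathbf K}(X)\boxtimes\hat{\mathbf K}_{\mathcal I}(G)$.

The right-hand sides denote spaces of finite sums of exterior products.

**Lemma 4.3.** *There exists $\nu_0\in\hat{\mathbf K}(G)$ such that $\chi\nu_0$ is the indicator function $\delta_1$ of $\{1\}$.*

Let $T'$ be an $F$-stable maximal torus and $\theta$ a character of $T'^F$. Let $\mathcal L_\theta$ be the rank one local system on $T'$ with characteristic function $\theta$. Let $K_{T',\theta}$ be the Weil complex induced from $\mathcal L_\theta$. It is the unshifted intersection cohomology extension of the associated local system on the regular semisimple set. We use three standard facts, valid for all $p$ and $q$; see [L1] and [L2, II, §8].

(i) As a complex, $K_{T',\theta}$ is the direct image of a rank one local system under the Grothendieck–Springer map. By 1.4(a), its constituents are those of $\mathrm{Av}(\mathcal L_B)$, where $\mathcal L\in\mathfrak s$ is obtained from $\mathcal L_\theta$ by conjugating $T'$ to $T$.

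(ii) The value of its characteristic function at an element with semisimple part $s$ has the form $\sum_x c_x\,\theta(x^{-1}sx)$. The sum is over $x\in G^F$ with $x^{-1}sx\in T'$, and the $c_x$ do not depend on $\theta$ [L2, II, 8.5].

(iii) The group $W$ acts on $K_{T,1}$. If $T_w$ is a torus of type $w$, then $K_{T_w,1}$ is $K_{T,1}$ with its Frobenius structure twisted by $w$. On the unipotent variety, the sign-isotypic summand of $K_{T,1}$ is the skyscraper at $1$ with stalk $H^{2d}(G/B)$, where $d=\dim G/B$.

By (ii), the function $|T_w^F|^{-1}\sum_\theta\chi[K_{T_w,\theta}]$ vanishes off the unipotent set. On that set it agrees with $\chi[K_{T_w,1}]$. By (iii), the sum of these functions weighted by $\mathrm{sgn}(w)$ is $|W|q^d\delta_1$. By (i), we may therefore take
$$\nu_0=\frac1{|W|\,q^d}\sum_{w\in W}\frac{\mathrm{sgn}(w)}{|T_w^F|}\sum_\theta\,[K_{T_w,\theta}].$$

**Theorem 4.4.** *Let $X$ be a variety with commuting left and right actions of $G$, all defined over $\mathbf F_q$, such that $B\times B$ has finitely many orbits. Let $\mathcal U(X)$ be the space of functions $X^F\to\bar{\mathbf Q}_l$ invariant under conjugation by $G^F$. Then the functions $\chi_A$, for $A\in\hat X^F$, form a basis of $\mathcal U(X)$.*

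We prove this in 4.5, together with the following substitute for the orthogonality relations. By 4.2(d) there is a finite expansion
$$|G^F|^{-2}\,\mathcal K(\nu_0)=\sum_{A,A'\in\hat X^F}n_{A,A'}\,[A]\boxtimes[A'].$$
Its coefficients satisfy

(a) $\sum_{A}n_{A,A'}\,(\chi_A,\chi_{A''})=\delta_{A',A''}$ for all $A',A''\in\hat X^F$;

(b) $\sum_{A,A'}n_{A,A'}\,\chi_A(x)\chi_{A'}(x')=|G^F|^{-1}\,\sharp\{h\in G^F;\ hxh^{-1}=x'\}$ for all $x,x'\in X^F$.

**4.5.** The functions $\chi_A$ are invariant by 4.1(a). Let $\mu\in\hat{\mathbf K}(X)$. By 4.2(d) we can write $\mathcal N(\mu)=\sum_j\beta_j\boxtimes\gamma_j$. Let $\nu\in\mathbf K(G)$ be any combination of equivariant simple perverse sheaves. Then 4.1(a), 4.2(b) and 4.2(c) give

(a) $|G^F|\,\mathrm{Av}(\nu*\mu)=\sum_j(\chi\gamma_j,\ \iota^*\chi\nu)\,\beta_j$.

So the class $\mathrm{Av}(\nu*\mu)$ depends on $\nu$ only through the function $\chi\nu$. The class $\nu_0$ has the same function as the skyscraper at $1$, which is the unit for convolution. Consequently
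$$\mathrm{Av}(\nu_0*\mu)=\mathrm{Av}\,\mu=|G^F|\,\mu.$$
Using 4.2(a) and 4.1(a), we deduce
$$pr_{2!}(\mathcal K(\nu_0)\otimes pr_1^*\mu)=|G^F|^2\mu.$$
By 4.2(c), this says that
$$\mu=\sum_{A,A'}n_{A,A'}\,(\chi_A,\chi\mu)\,[A'].$$
Taking $\mu=[A'']$ gives 4.4(a). The same identity shows that $\chi\mu=0$ implies $\mu=0$. Thus the $\chi_A$ are linearly independent.

Since $\chi\nu_0=\delta_1$, the function of $u_!(\nu_0\boxtimes\bar{\mathbf Q}_l)$ is the indicator of the diagonal in $X^F\times X^F$. Averaging over $G^F\times G^F$ gives 4.4(b). For fixed $x$, the right side of 4.4(b) is a nonzero multiple of the indicator of the $G^F$-orbit of $x$. The left side is a combination of the $\chi_{A'}$. Hence the $\chi_{A'}$ span $\mathcal U(X)$, and Theorem 4.4 follows.

## 5. Series and families

**5.1.** The space $\mathcal U(G)$ is the centre of the group algebra of $G^F$. It acts on $\mathcal U(X)$ by
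$$(f*f')(x)=\sum_{g\in G^F}f(g)f'(g^{-1}x).$$
For an irreducible character $\rho$ of $G^F$ put $\mathcal U(X)_\rho=\rho*\mathcal U(X)$. Then $\mathcal U(X)=\bigoplus_\rho\mathcal U(X)_\rho$.

**Theorem 5.2.** *Let $\mathcal I$ be an ideal. Then $I=\chi(\hat{\mathbf K}_{\mathcal I}(G))$ is an ideal of $\mathcal U(G)$, and so is spanned by irreducible characters. The functions $\chi_A$, for $A\in\hat X_{\mathcal I}^F$, form a basis of $\bigoplus_{\rho\in I}\mathcal U(X)_\rho$.*

Let $\nu\in\hat{\mathbf K}_{\mathcal I}(G)$ and $\mu\in\hat{\mathbf K}(X)$. By 4.2(a), (c) and (d), the class $\mathrm{Av}(\nu*\mathrm{Av}\,\mu)$ lies in $\hat{\mathbf K}_{\mathcal I}(X)$. Its function is $|G^F|^2\,\chi\nu*\chi\mu$. With Theorem 4.4 this gives
$$I*\mathcal U(X)\subset\chi(\hat{\mathbf K}_{\mathcal I}(X)).$$
The case $X=G$ shows that $I$ is an ideal. Let $I'$ be the complementary ideal.

Conversely, let $\mu\in\hat{\mathbf K}_{\mathcal I}(X)$ and $f\in I'$. Write $f=\chi\nu$ with $\nu\in\hat{\mathbf K}(G)$. By 4.2(d), we may take all $\gamma_j$ in 4.5(a) to lie in $\hat{\mathbf K}_{\mathcal I}(G)$. Then
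$$(\chi\gamma_j,\iota^*f)=(f*\chi\gamma_j)(1)=0.$$
Applying $\chi$ to 4.5(a) gives $f*\chi\mu=0$. So $I'$ annihilates $\chi\mu$, which means that $\chi\mu\in I*\mathcal U(X)$. Linear independence is part of Theorem 4.4.

**5.3.** Let $\mathfrak o$ be a $W$-orbit in $\mathfrak s$. The members of $\mathcal S(G)$ with left weight in $\mathfrak o$ form an ideal. We denote the corresponding set of character sheaves on $X$ by $\hat X_{\mathfrak o}$. By 2.1(a), it consists of the constituents of $\mathrm{Av}\,S$, for $S\in\mathcal S(X)$ with left weight in $\mathfrak o$.

Let $\mathcal E(\mathfrak o)$ be the set of irreducible constituents of the Deligne–Lusztig characters $R_{T'}^\theta$ for which $\mathcal L_\theta$ is conjugate to a member of $\mathfrak o$. The nonempty sets $\mathcal E(\mathfrak o)$ are the geometric Lusztig series, and they cover all irreducible characters [DL]. We show:

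(a) *The functions $\chi_A$, for $A\in\hat X_{\mathfrak o}^F$, form a basis of $\bigoplus_{\rho\in\mathcal E(\mathfrak o)}\mathcal U(X)_\rho$.*

We use two known results. The sets $\hat G_{\mathfrak o}$ are pairwise disjoint [L2, III, §11]. Also $\chi[K_{T',\theta}]=\pm R_{T'}^\theta$; see [L3] and [Sh], and [GRV, 8.6.5] for a proof without restrictions on $p$ or $q$.

Let $I(\mathfrak o)$ be the ideal of $\mathcal U(G)$ given by Theorem 5.2. By the second result and 4.3(i), it contains the relevant $R_{T'}^\theta$. It therefore contains $\mathcal E(\mathfrak o)$. By the first result and Theorem 4.4, the sum of the $I(\mathfrak o)$ is direct. Hence $I(\mathfrak o)$ is exactly the span of $\mathcal E(\mathfrak o)$, and (a) follows from Theorem 5.2.

**5.4.** In this subsection only, assume that $G$ is split with connected centre and that $p$ is good. Let $S_w$ be the simple perverse sheaf attached to the constant local system on $BwB$. Let $\preceq$ be the two-sided Kazhdan–Lusztig preorder on $W$. We normalize it so that $S_z$ occurs in $S_w*S_y$ or $S_y*S_w$ only when $z\preceq w$. If $\Omega\subset W$ is closed downwards, then $\{S_w;\,w\in\Omega\}$ is an ideal. Write $\hat X_\Omega$ for the corresponding set of character sheaves.

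By [L5, §41], each unipotent character sheaf $C$ on $G$ determines a two-sided cell $\mathbf c$. It occurs in $\mathrm{Av}\,S_w$ for some $w\in\mathbf c$, and it occurs only for $w\succeq\mathbf c$. The sheaves with a given cell $\mathbf c$ form a family in the sense of [L2, III, §16]. By [Sh], their characteristic functions have the same span as a family $\mathfrak F_{\mathbf c}$ of unipotent characters. Theorem 5.2 now gives:

(a) *The functions $\chi_A$, for $A\in\hat X_\Omega^F$, form a basis of $\bigoplus_{\mathbf c\subset\Omega}\bigoplus_{\rho\in\mathfrak F_{\mathbf c}}\mathcal U(X)_\rho$.*

## 6. Double cosets

**6.1.** Let $K_1,K_2$ be closed, connected, $F$-stable subgroups of $G$, each with finitely many orbits on $G/B$. This holds for spherical subgroups [Kn]. In particular it holds for the identity component of the fixed group of an involution when $p\ne2$ [Sp].

Put $X=G/K_1\times K_2\backslash G$. The left action is on the first factor and the right action is on the second, so $X$ is spherical. Consider the principal bundles
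$$X\leftarrow G\times G\to G,\qquad (xK_1,K_2y)\leftarrow(x,y)\mapsto yx.$$
Their structure groups are connected. They identify the equivariant simple perverse sheaves on $X$ with the $K_2\times K_1$-equivariant simple perverse sheaves on $G$.

By Lemma 1.3(b), the character sheaves become the constituents of the convolutions $S_2*S_1$. Here $S_1$ is simple on $G$, right $K_1$-equivariant, and has a left weight. Symmetrically, $S_2$ is simple, left $K_2$-equivariant, and has a right weight. We call these constituents the *character sheaves of $K_2\backslash G/K_1$*.

By Lang's theorem, $\mathcal U(X)$ is the space of functions on $K_2^F\backslash G^F/K_1^F$, and $\mathcal U(G)$ acts on it by ordinary convolution. Thus $\mathcal U(X)_\rho$ is the space of bi-invariant matrix coefficients of $\rho$. Theorem 4.4 and 5.3(a) take the following form.

**Corollary 6.2.** *The characteristic functions of the $F$-stable character sheaves of $K_2\backslash G/K_1$ form a basis of the functions on $K_2^F\backslash G^F/K_1^F$. Those belonging to $\mathfrak o$ have the same span as the bi-invariant matrix coefficients of the representations in $\mathcal E(\mathfrak o)$. Their number is*
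$$\sum_{\rho\in\mathcal E(\mathfrak o)}\dim\rho^{K_1^F}\cdot\dim\rho^{K_2^F}.$$

Disconnected subgroups are covered by applying Theorem 4.4 to the same $X$. In that case $X^F$ also accounts for the twisted rational forms of $K_1$ and $K_2$.

**6.3.** For example, let $G=PGL_2$ and $K_1=K_2=T$, the split torus. There are five character sheaves with $\mathfrak o=\{\bar{\mathbf Q}_l\}$. Up to shift, they are the constant sheaves on $G$ and on the four divisors $\{g;\ g(a)=a'\}$, where $a,a'\in\{0,\infty\}\subset\mathbf P^1$. The trivial and Steinberg representations have $T^F$-invariants of dimensions $1$ and $2$. So the count in Corollary 6.2 reads $5=1^2+2^2$. The five functions are visibly not orthogonal.

**6.4.** Finally we allow a twist. Let $X$ carry commuting left and right actions of $G$. Let $H$ be a connected commutative linear algebraic group acting on $X$ and commuting with both. All of this is defined over $\mathbf F_q$. We now assume only that $B\times B\times H$ has finitely many orbits.

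Let $\psi$ be a character of $H^F$. Let $\mathcal E_\psi$ be the rank one summand of the direct image of $\bar{\mathbf Q}_l$ under the Lang map whose characteristic function is $\psi$. Define $\mathcal S(X,\psi)$ and $\hat X(\psi)$ as in 2.2, requiring in addition the weight $\mathcal E_\psi$ for $H$.

**Theorem 6.5.** *The characteristic functions of the $F$-stable members of $\hat X(\psi)$ form a basis of the space of conjugation invariant functions $f$ on $X^F$ satisfying $f(hx)=\psi(h)f(x)$ for all $h\in H^F$.*

The functors $\mathrm{Av}$ and $*$ preserve weights for $H$. Lemma 1.3 applies with $R=B\times B\times H$. Hence Lemma 2.3 remains valid. So does Proposition 3.2, provided $E$ has a weight for $H$ in each variable on which $H$ acts; the factors $A,A'$ then have these weights. Proposition 3.4(b) follows unchanged.

In the definition of $\mathcal K$, replace $\Delta$ by the direct image with compact support of $\mathcal E_\psi\boxtimes\bar{\mathbf Q}_l$ under $(h,x)\mapsto(x,hx)$. This complex has weight $\mathcal E_{\psi^{-1}}$ in the first variable and $\mathcal E_\psi$ in the second. The proof of Proposition 3.4(a) then gives factors $A\in\hat X(\psi^{-1})$ and $A'\in\hat X(\psi)$.

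In 4.2(a), the class $\mathrm{Av}\,\mu$ is now also convolved with $\mathcal E_\psi$ along $H$. For $F$-stable $A\in\hat X(\psi)$, the argument of 4.1(a) shows that the inverse image of $[A]$ under the action of $H$ is $[\mathcal E_\psi]\boxtimes[A]$. So $\chi_A$ transforms by $\psi$, and the extra convolution multiplies $[A]$ by $|H^F|$. The first half of 4.5 therefore proves linear independence, with $|G^F|^2|H^F|$ in place of $|G^F|^2$.

The function of $\mathcal K(\nu_0)$ is now
$$(x,x')\mapsto|G^F|\sum\psi(h),$$
summed over the pairs $(g,h)\in G^F\times H^F$ with $x'=h\cdot gxg^{-1}$. As $x$ varies, these functions of $x'$ span the required space. Each is a combination of the $\chi_{A'}$ with $A'\in\hat X(\psi)$, which proves the theorem.

**6.6.** In the situation of 6.1, let $K_i'\subset K_i$ be closed, connected, normal, $F$-stable subgroups with commutative quotients. Apply Theorem 6.5 to
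$$X=G/K_1'\times K_2'\backslash G,\qquad H=K_1/K_1'\times K_2/K_2'.$$
We obtain a basis of the functions on $G^F$ which transform under $K_1^F$ and $K_2^F$ by prescribed characters of these quotients. This includes the Hecke algebras of the Gelfand–Graev, Bessel and Shalika models.
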